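\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\bS}{\mathbf S}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\age}{age}

\begin{document}
\title[Discriminants and orbifold quantum cohomology]
{Discriminant ideals and semisimplicity of orbifold quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finite subgroup of a connected linear algebraic group acting on a smooth projective variety $X$. We prove that, along the untwisted sector, the big orbifold quantum cohomology of $[X/\Gamma]$ is the center of a twisted group algebra of $\Gamma$ over the quantum cohomology of $X$. The discriminants of the two quantum cohomology algebras therefore have the same zero set. We also prove that a smooth projective Deligne--Mumford stack on which a torus acts with finitely many fixed points has generically semisimple non-equivariant quantum cohomology. As applications, we obtain generic semisimplicity for the quotient of a smooth projective spherical $G$-variety by an arbitrary finite subgroup of $G$, for the orbifold symmetric powers of such varieties, and for all weighted flag varieties.
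\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting}
Let $\X$ be a smooth proper Deligne--Mumford stack over $\C$ with projective coarse moduli space; we call it a \emph{projective orbifold}. Its big quantum cohomology $\QH(\X)$ is a family of commutative algebra structures on the even cohomology of the inertia stack $I\X$, parametrized by a formal neighborhood of $0$ in that cohomology. The \emph{discriminant} $\Delta(\X)$ is the determinant of the trace form of this family, and it vanishes exactly where the algebra fails to be semisimple. One calls $\QH(\X)$ \emph{generically semisimple} if $\Delta(\X)\neq0$.

Dubrovin's conjecture \cite{D}, read for orbifolds, predicts generic semisimplicity when the derived category of $\X$ has a full exceptional collection. Exceptional objects are invariant under connected groups of automorphisms. By Elagin \cite{E}, a full exceptional collection on a variety $X$ which is invariant under a finite group $\Gamma$ yields one on $[X/\Gamma]$. Semisimplicity should therefore pass from $X$ to $[X/\Gamma]$ whenever $\Gamma$ lies in a connected linear group acting on $X$.

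We prove this prediction. We also treat orbifolds with a torus action having finitely many fixed points. For these, semisimplicity of the \emph{equivariant} theory follows from localization, and the problem is to show that it survives when the equivariant parameters are set to zero.

\subsection{Results}
Let $\K$ be the field of Puiseux series in the Novikov variable $q$, and let $t$ denote the deformation parameters. The precise conventions are in \S\ref{conv}. If $\Gamma$ acts trivially on $H^*(X)$, the parameters of $X$ are the parameters in the untwisted sector of $[X/\Gamma]$. A subscript $\mathrm{un}$ means that all the other parameters have been set to zero.

\begin{main}
In {\rm(a)}, {\rm(b)} and {\rm(e)}, let $G$ be a connected linear algebraic group acting on a smooth projective variety $X$, and let $\Gamma$ be a finite subgroup of $G$.

{\rm(a)} The algebra $\QH([X/\Gamma])_{\mathrm{un}}$ is the center of a twisted group algebra of $\Gamma$ over $\QH(X)$.

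{\rm(b)} The discriminants $\Delta([X/\Gamma])_{\mathrm{un}}$ and $\Delta(X)$ have the same zero set in $\Spec\K[[t]]$. In particular, if $\QH(X)$ is generically semisimple, so is $\QH([X/\Gamma])$. The small quantum cohomology of $[X/\Gamma]$ is semisimple if and only if that of $X$ is.

{\rm(c)} Let $\C^\times$ act on a projective orbifold $\X$. The trace forms of the equivariant and the non-equivariant big quantum cohomology of $\X$ have the same generic rank.

{\rm(d)} If a torus acts on a projective orbifold $\X$ with finitely many fixed points on the coarse moduli space, then $\QH(\X)$ is generically semisimple.

{\rm(e)} If a maximal torus of $G$ has finitely many fixed points on $X$, then $\QH([X/\Gamma])$ is generically semisimple.
\end{main}

No positivity is assumed, and generic stabilizers are allowed. In (a)--(c) the fixed loci are arbitrary. The group $\Gamma$ in (e) need not normalize any nontrivial torus of $G$, and $[X/\Gamma]$ need not carry a nontrivial torus action. In (d) and (e) the inertia stack has no odd cohomology, so these parts concern the whole quantum cohomology. We do not prove Dubrovin's conjecture in general, and we make no assertion about its refinement involving Stokes matrices.

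Sect.~\ref{defs} contains the definitions. In Sect.~\ref{seidel} we construct a unit in the equivariant quantum cohomology of an orbifold with a $\C^\times$-action. The Main Theorem is deduced from its properties in Sect.~\ref{pf}, and applications are given in Sect.~\ref{apps}.

\subsection{Outline of the proof}
A $\C^\times$-action on $\X$ defines an $\X$-bundle over $\PP^1$. Counting its sections gives an element $s$ of the equivariant quantum cohomology. A degree argument shows that $s$ remains a unit when the equivariant parameter $\lambda$ is set to zero.

For (a), each $g\in\Gamma$ lies in a one-parameter subgroup of $G$. The quotient of that subgroup by $\langle g\rangle$ acts on $[X/\langle g\rangle]$, and the corresponding unit $s$ lies in the sector of a generator of $\langle g\rangle$. Hence every sector of the $\Gamma$-graded algebra underlying $\QH([X/\Gamma])$ contains a unit, and this algebra is a twisted group algebra.

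For (c), regard $\log s$ as a vector field on the parameter space. Taking traces in a differential equation satisfied by $s$, we find that $\partial_\lambda+\log s$ preserves every discriminant ideal. This vector field is transverse to the hyperplane $\lambda=0$, so no nonzero discriminant ideal can vanish along that hyperplane.

\subsection{Historical remarks}
Generic semisimplicity for toric varieties and toric stacks was obtained through mirror symmetry, in work of Iritani \cite{I1} and of Coates, Corti, Iritani and Tseng \cite{CCIT}. Coadjoint varieties were treated by Perrin and Smirnov \cite{PS}. Its behavior under blowing up points was studied by Bayer \cite{Ba}, and for smooth points of orbifolds by Gomez Saltachin \cite{GS}.

The element $s$ goes back to Seidel \cite{S}. Tseng and Wang \cite{TW} constructed Seidel elements in the small quantum cohomology of symplectic orbifolds. The equivariant refinement, the shift operator, is due to Braverman, Maulik and Okounkov \cite{BMO}, following Okounkov and Pandharipande. Iritani \cite{I2} developed it for the big quantum cohomology of varieties, and our Proposition \ref{factor} follows his localization argument. The interpretation of $\log s$ as the variable conjugate to $\lambda$ is part of Teleman's picture in \cite{Te}. The freeness of the sectors in Proposition \ref{units} is an algebraic counterpart of the fact that the Floer cohomology of a Hamiltonian diffeomorphism is isomorphic to quantum cohomology.

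\subsection{Notation}
Cohomology has complex coefficients, and $H(Y)$ denotes the part of $H^*(Y)$ of even ordinary degree. We put $T=\C^\times$ and $H_T(\mathrm{pt})=\C[\lambda]$. Degrees are complex degrees, shifted by age on $I\X$. The action of a torus on a moduli stack is replaced by that of a finite cover whenever localization requires it, so weights may be rational.

\section{Basic definitions}\label{defs}

\subsection{Quantum cohomology}\label{conv}
We use the genus zero Gromov--Witten theory of \cite{CR,AGV}. Invariants are integrals over the virtual class of the stack of twisted stable maps of \cite{AGV}. The cohomology of the rigidified inertia stack is identified with that of $I\X$. The pairing $(\,,\,)$ is the orbifold Poincar\'e pairing on $I\X$, and $\psi$ denotes the cotangent line class of the coarse curve.

Fix an ample rational class $\omega$ on the coarse space of $\X$, and weight a curve class $\beta$ by $q^{\omega\cdot\beta}$. For quotients of $X$ we use classes induced by a single ample class on $X$. The choice of $\omega$ is arbitrary. If $\Delta(\X)\ne0$ for this specialization of the Novikov variables, the same holds over the full Novikov ring.

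Choose a homogeneous basis $\{\phi_a\}$ of $H(I\X)$, and put $\tau=\sum t^a\phi_a$ and $\partial_a=\partial/\partial t^a$. Omitting unstable terms, set
\[
\lla\alpha_1,\dots,\alpha_m\rra=\sum_{\beta,k}\frac{q^{\omega\cdot\beta}}{k!}
\langle\alpha_1,\dots,\alpha_m,\tau,\dots,\tau\rangle_{0,m+k,\beta}.
\]
The formula $(\alpha_1\star\alpha_2,\alpha_3)=\lla\alpha_1,\alpha_2,\alpha_3\rra$ defines the algebra $\QH(\X)$, which is free over $\K[[t]]$ with basis $\{\phi_a\}$. Its fiber at $t=0$ is the small quantum cohomology.

Suppose that $T$ acts on $\X$. The components of $I\X$ are smooth and projective, hence equivariantly formal. We lift $\{\phi_a\}$ to a homogeneous $\C[\lambda]$-basis of $H_T(I\X)$. The pairing is unimodular over $\C[\lambda]$, and the equivariant invariants are polynomials in $\lambda$. Thus the same formula defines an algebra $\QH_T(\X)$, free over
\[
\OO=\K[[\lambda,t]],
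\]
whose reduction modulo $\lambda$ is $\QH(\X)$. Write $C_x$ for the matrix of multiplication by $x$, and $C_a=C_a(\lambda)$ for $C_{\phi_a}$. These matrices are self-adjoint, and the symmetry of the invariants gives
\begin{equation}\label{sym}
\partial_aC_b=\partial_bC_a .
\end{equation}
Define a matrix $L=L(\lambda,z)$ by
\[
(L\alpha_1,\alpha_2)=(\alpha_1,\alpha_2)+\Big\langle\!\!\Big\langle\frac{\alpha_1}{z-\psi},\alpha_2\Big\rangle\!\!\Big\rangle .
\]
By localization, it is a series in $q$ and $t$ with coefficients in $\C(\lambda,z)$. Its constant term is the identity. The topological recursion relation \cite{Ts} gives
\begin{equation}\label{qde}
z\,\partial_aL=C_aL .
\end{equation}

\subsection{Discriminant ideals}\label{disc}
Let $A$ be a commutative algebra, free with finite basis $\{\phi_a\}$ over a $\mathbb Q$-algebra $R$. Its trace form has matrix $h=[\tr(C_aC_b)]$. The $j$-th \emph{discriminant ideal} $D_j(A/R)$ is generated by the $j\times j$ minors of $h$, and the discriminant is $\det h$.

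A geometric fiber of $A$ has finitely many characters $\chi_i$. If $m_i$ is the dimension of the local factor belonging to $\chi_i$, then on that fiber
\begin{equation}\label{gram}
h_{ab}=\sum_i m_i\,\chi_i(\phi_a)\chi_i(\phi_b).
\end{equation}
Distinct characters are linearly independent, so the rank of $h$ is the number of characters. In particular, the fiber is semisimple exactly when $\det h\neq0$. For the noncommutative version of this description, in which these ideals are called modified discriminant ideals, see Brown and Yakimov \cite{BY}.

\subsection{The graded algebra of a global quotient}\label{graded}
Let a finite group $\Gamma$ act on a smooth projective variety $X$, trivially on $H^*(X)$. The Gromov--Witten invariants of $[X/\Gamma]$ refine to a $\Gamma$-equivariant cohomological field theory in the sense of Jarvis, Kaufmann and Kimura \cite{JKK}. This is due to Petersen \cite{P}, and in degree zero the product is that of Fantechi and G\"ottsche \cite{FG}. Inserting the invariant untwisted class $\tau\in H(X)$ gives a product on
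\[
\HH(X,\Gamma)=\bigoplus_{g\in\Gamma}\HH_g,\qquad \HH_g=H(X^g)\otimes\K[[t]].
\]
We need the following properties.
\begin{enumerate}
\item $\HH(X,\Gamma)$ is an associative unital $\Gamma$-graded algebra. The group $\Gamma$ acts on it by automorphisms, and $ab=(g\cdot b)\,a$ for $a\in\HH_g$ and all $b$.
\item $\HH_1=\QH(X)$ and $\HH(X,\Gamma)^\Gamma\cong\QH([X/\Gamma])_{\mathrm{un}}$.
\item For a subgroup $\Gamma'$, the subalgebra $\bigoplus_{g\in\Gamma'}\HH_g$ is $\HH(X,\Gamma')$.
\end{enumerate}
Property (3) comes from the definition of the product $\HH_g\times\HH_{g'}\to\HH_{gg'}$. It counts equivariant maps to $X$ from pointed covers with monodromy $(g,g',(gg')^{-1})$, and these covers are induced from $\langle g,g'\rangle$.

\section{Seidel elements of projective orbifolds}\label{seidel}

In this section $T$ acts on a projective orbifold $\X$, with arbitrary fixed locus.

\subsection{The shift operator}
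Let
\[
E=[(\X\times(\C^2\setminus0))/\C^\times],\qquad \sigma\cdot(x,v)=(\sigma x,\sigma^{-1}v).
\]
This is a projective orbifold and an $\X$-bundle over $\PP^1$. Its inertia stack is the associated $I\X$-bundle. The torus $\widehat T=T\times\C^\times$ acts by
\[
(\theta,u)[x,(v_1,v_2)]=[\theta x,(v_1,uv_2)].
\]
Let $z$ be the equivariant parameter of the second factor.

On the fibers $\iota_0\colon\X_0\to E$ and $\iota_\infty\colon\X_\infty\to E$ over $[1:0]$ and $[0:1]$, the element $(\theta,u)$ acts as $\theta$ and as $\theta u$, respectively. The normal weights of these fibers are $z$ and $-z$. Pulling back along the natural map $[IE/\widehat T]\to[I\X/T]$ sends a class $\alpha$ to a class $\widehat\alpha$. Its restriction to $\X_0$ is $\alpha$, and its restriction to $\X_\infty$ is $\alpha$ with $\lambda$ replaced by $\lambda+z$. We use the restrictions of the $\widehat\phi_a$ as bases for both fibers. Thus the quantum products of the two fibers have matrices $C_a(\lambda)$ and $C_a(\lambda+z)$.

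An equivariant lift of $\omega$ gives in the same way a relatively ample class $\widehat\omega$ on $E$. Define a matrix $\bS$ by
\begin{equation}\label{Sdef}
(\bS\phi_a,\phi_b)=\sum_{\beta,k}\frac{q^{\widehat\omega\cdot\beta}}{k!}
\langle\iota_{0*}\phi_b,\iota_{\infty*}\phi_a,\widehat\tau,\dots,\widehat\tau\rangle^{E,\widehat T}_{0,2+k,\beta},
\end{equation}
where $\beta$ runs over the classes of degree one over $\PP^1$, and the pairing is that of $\X_0$. The moduli stacks are proper, and $\widehat\omega$ becomes ample after adding a multiple of the fiber class. So, for some $N$, the entries of $\bS$ lie in
\[
R=\C[\lambda,z]((q^{1/N}))[[t]].
\]

Let $F$ run over the components of the $T$-fixed locus of $I\X$. Denote by $w_F$ the sum of the weights of $T$ on the tangent space of $\X$ at a point of $F$.

\begin{proposition}\label{factor}
There is a matrix $M$, independent of $t$, such that
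\begin{equation}\label{fac}
\bS=L(\lambda,z)\,M\,L(\lambda+z,-z)^*,
\end{equation}
where $*$ denotes the adjoint on $\X_\infty$. Moreover $\det M=q^{c}f(\lambda,z)$, where $c\in\mathbb Q$ and $f$ is a nonzero homogeneous rational function of degree
\begin{equation}\label{deg}
\epsilon\sum_F w_F\dim H(F).
\end{equation}
The sign $\epsilon=\pm1$ does not depend on $\X$ or on the action.
\end{proposition}

\begin{proof}
We apply virtual localization \cite{GP,CKL} to \eqref{Sdef}. See \cite{L} for the formula in the case of twisted stable maps.

\emph{Horizontal components.} A fixed map of degree one over $\PP^1$ has exactly one component which dominates $\PP^1$. All other components, and all markings, lie over $0$ or $\infty$. In a term which contributes, the first marking lies over $0$ and the second over $\infty$. So the horizontal component has exactly two special points. Let $\mathcal F$ be the fixed stack of these two-pointed horizontal maps.

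Over $\PP^1\setminus\infty$ the bundle is $\X\times\mathbb A^1$, with $T$ acting on the first factor and $u$ on the second. A fixed section therefore has constant coarse image $x$ in $\X$, and $x$ is $T$-fixed. Over $\C^\times$ it is a map to the residual gerbe $B\Gamma_x$, determined by the conjugacy class of its monodromy. Conversely, each such map extends uniquely to a representable map from a twisted curve with orbifold points at most at $0$ and $\infty$. The same description holds in the chart at $\infty$. Hence both evaluation maps induce homeomorphisms from the coarse space of $\mathcal F$ onto that of $\bigsqcup F$.

Along such a section, consider the part of the vertical tangent bundle of $T$-weight zero. The stabilizer of $x$ in $[\X/T]$ acts on it through its finite component group. It is thus a flat bundle with finite monodromy on a genus zero twisted curve with at most two orbifold points. Its pushforward to $\PP^1$ is a sum of line bundles of degrees $0$ and $-1$, so its $H^1$ vanishes. It follows that $\mathcal F$ is smooth, and that its virtual class is its fundamental class.

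Define $M$ by letting $(M\phi_a,\phi_b)$ be the contribution of $\mathcal F$ to the terms of \eqref{Sdef} with $k=0$. Then $M$ is the composite of the following maps: restriction to the fixed locus of $I\X_\infty$; pullback to $\mathcal F$; multiplication by $-z^2q^{\widehat\omega\cdot\beta}/e(N^{\mathrm{vir}})$; and pushforward to $I\X_0$, up to inversion of sectors and nonzero rational factors. Each of them is invertible over $\C(\lambda,z)((q^{1/N}))$. The class $\beta$ is constant on each component of $\mathcal F$. Hence $\det M=q^cf$ with $0\neq f\in\C(\lambda,z)$.

\emph{The degree.} The moduli stack of two-pointed maps of class $\beta$ has virtual dimension $\dim\X+2+c_1(T_{E/\PP^1})\cdot\beta$, less the two ages. Each of $\iota_{0*}$ and $\iota_{\infty*}$ raises degree by one. So the block of $M$ belonging to $F$ shifts degree by $-c_1(T_{E/\PP^1})\cdot\beta$. Along a horizontal section, $\det T_{E/\PP^1}$ is the line bundle associated with the weight $w_F$. The shift is therefore $\epsilon w_F$ for a universal sign $\epsilon$. The source and target of $M$ have bases of the same degrees, and \eqref{deg} follows.

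\emph{Vertical components.} Suppose that a stable curve in $\X_0$ is attached to the horizontal component at a node with stabilizer of order $r$. Smoothing the node contributes $r/(z-\psi)$. The two curves are glued over the rigidified inertia stack. On the relevant component, its diagonal class is $r^{-1}\sum\phi_c\otimes\phi^c$, where $\{\phi^c\}$ is the dual basis for $(\,,\,)$. The two factors involving $r$ cancel. The direction normal to $\X_0$ contributes $z^{-1}$ on the vertical curve and $z$ at the node, and these cancel too.

The remaining factors on the vertical curve are those in the localization formula for $\X_0$. The sum over all vertical curves therefore replaces the insertion $\phi_b$ on the horizontal component by
\[
\sum_c\Big\langle\!\!\Big\langle\frac{\phi_c}{z-\psi},\phi_b\Big\rangle\!\!\Big\rangle\phi^c .
\]
If there is no vertical curve over $0$, the insertion is $\phi_b$ itself. The total is $L(\lambda,z)^*\phi_b$. In the same way, the insertion at $\infty$ becomes $L(\lambda+z,-z)^*\phi_a$. This proves \eqref{fac}.
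\end{proof}

\subsection{Invertibility}

\begin{lemma}\label{invert}
The matrix $\bS$ is invertible over $R$.
\end{lemma}

\begin{proof}
Both factors $L$ in \eqref{fac} have constant term $1$. So the term of lowest order in $q$ of $\det\bS|_{t=0}$ is $q^cf$. Since $\det\bS\in R$, the function $f$ is a polynomial, and \eqref{deg} is nonnegative.

Apply this to the inverse action of $T$. It has the same fixed components and the opposite weights, so \eqref{deg} is also nonpositive. Hence $f$ is a nonzero constant, and $\det\bS$ is a unit of $R$.
\end{proof}

Write $\bS=S_0+zS_1+\cdots$, and regard $S_0,S_1$ as matrices over $\OO$. The \emph{Seidel element} is $s=S_0(1)\in\QH_T(\X)$.

\begin{proposition}\label{trace}
The element $s$ is a unit of $\QH_T(\X)$. For all $x\in\QH_T(\X)$ and all $a$,
\begin{equation}\label{tr1}
\tr\big(C_xC_s^{-1}\partial_aC_s\big)=-\tr\big(C_x\,\partial_\lambda C_a\big).
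\end{equation}
\end{proposition}

\begin{proof}
By \eqref{qde} and \eqref{fac},
\[
z\,\partial_a\bS=C_a(\lambda)\bS-\bS\,C_a(\lambda+z).
\]
The constant term in $z$ says that $S_0$ commutes with every $C_a$. Thus $S_0=C_s$, and $s$ is a unit by Lemma \ref{invert}. The linear term in $z$ reads
\[
\partial_aC_s=[C_a,S_1]-C_s\,\partial_\lambda C_a .
\]
Multiply on the left by $C_xC_s^{-1}$ and take traces. The commutator contributes zero, because $C_xC_s^{-1}$ commutes with $C_a$.
\end{proof}

\section{Proof of the main result}\label{pf}

\subsection{Units in the twisted sectors}
Let $G$, $X$ and $\Gamma$ be as in the Main Theorem. Since $G$ is connected, $\Gamma$ acts trivially on $H^*(X)$, and \S\ref{graded} applies.

\begin{proposition}\label{units}
For every $g\in\Gamma$, the sector $\HH_g$ contains a unit of $\HH(X,\Gamma)$.
\end{proposition}

\begin{proof}
Let $r$ be the order of $g$. Being semisimple, $g$ lies in a torus of $G$. So there is a homomorphism $\nu\colon\C^\times\to G$ with $\nu(e^{2\pi i/r})=g$. Identify $\langle g\rangle$ with $\mu_r$ by means of $\nu$.

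The connected group $\nu(\C^\times)$ preserves each $X^{g^j}$, so $\mu_r$ acts trivially on $\HH(X,\mu_r)$. By \S\ref{graded}(2) and (3),
\begin{equation}\label{cyc}
\QH([X/\mu_r])_{\mathrm{un}}=\bigoplus_{j=0}^{r-1}\HH_{g^j}.
\end{equation}

The torus $T=\C^\times/\mu_r$ acts on $\X=[X/\mu_r]$, with quotient stack $[X/\C^\times]$. For this action,
\[
E=[(X\times(\C^2\setminus0))/\C^\times],\qquad \sigma\cdot(x,v)=(\nu(\sigma)x,\sigma^{-r}v).
\]
The standard character of $\C^\times$ defines a line bundle $\mathcal L$ on $E$ whose $r$-th power is pulled back from a line bundle of degree $\pm1$ on $\PP^1$. So $\mathcal L$ has degree $\pm1/r$ on every curve counted in \eqref{Sdef}, with a fixed sign.

The degree of a line bundle on a balanced twisted curve is congruent modulo $\mathbb Z$ to the sum of its ages at the markings. On the sector of $g^j$, the age of $\mathcal L$ is $j/r$. Now take $\tau$ untwisted, and take the insertion at $\infty$ to be $1$. The marking over $0$ must then lie in the sector of $g^{\pm1}$. Hence $s|_{\lambda=0}$, restricted to the untwisted parameters, is homogeneous of degree $g$ or $g^{-1}$ in \eqref{cyc}. It is a unit by Proposition \ref{trace}. Either it or its inverse lies in $\HH_g$.
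\end{proof}

\subsection{Proof of the Main Theorem - I}
We prove (a) and (b). Put $\HH=\HH(X,\Gamma)$ and $A=\HH_1=\QH(X)$, and choose units $u_g\in\HH_g$. By \S\ref{graded}(1), every invariant element of $\HH$ is central. Conversely, a central element is invariant, because $u_gbu_g^{-1}=g\cdot b$. Thus
\[
Z(\HH)=\HH^\Gamma\cong\QH([X/\Gamma])_{\mathrm{un}}.
\]
In particular $A$ is central. Since $\HH_gu_g^{-1}\subseteq A$, we have $\HH_g=Au_g$. Therefore $u_gu_{g'}=\alpha(g,g')u_{gg'}$ for a $2$-cocycle $\alpha\colon\Gamma\times\Gamma\to A^\times$. This proves (a).

Let $\kappa$ be an algebraic closure of the residue field of a prime of $\K[[t]]$. It has characteristic zero, so taking $\Gamma$-invariants commutes with base change to $\kappa$.

If $A\otimes\kappa$ is semisimple, then $\HH\otimes\kappa$ is a product of twisted group algebras over $\kappa$. It is semisimple by Maschke's theorem, so its central subalgebra $\HH^\Gamma\otimes\kappa$ is reduced. Conversely, if $\HH^\Gamma\otimes\kappa$ is reduced, so is its subalgebra $A\otimes\kappa$. By \S\ref{disc}, the two discriminants vanish at the same primes. Taking the zero ideal and the maximal ideal gives the last two assertions of (b). \qed

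\subsection{A derivation preserving the discriminant ideals}
Return to an action of $T$ on a projective orbifold $\X$, and put $A=\QH_T(\X)$. We shall use the following observation. Let $\partial$ be a derivation, applied to matrices entrywise, and let $Y$ be a matrix commuting with an idempotent matrix $e$. Then
\begin{equation}\label{idem}
\tr(Y\partial e)=0,\qquad\text{and hence}\qquad\tr(e\,\partial Y)=\partial\tr(eY).
\end{equation}
Indeed, differentiating $e^2=e$ gives $\partial e=e(\partial e)(1-e)+(1-e)(\partial e)e$.

\begin{lemma}\label{log}
There is an element $\ell\in A$ such that, for all $x\in A$ and all $a$,
\begin{equation}\label{tr2}
\tr(C_x\,\partial_aC_\ell)=-\tr(C_x\,\partial_\lambda C_a).
\end{equation}
\end{lemma}

\begin{proof}
The ring $\OO$ is complete and local, and its residue field $\K$ is algebraically closed. So $A$ is a finite product of complete local rings with residue field $\K$. The unit $s$ can therefore be written as $s=\gamma(1+n)$, where $\gamma$ is a combination of the primitive idempotents of $A$ with coefficients in $\K^\times$, and $n$ lies in the Jacobson radical. The series $\ell=\log(1+n)$ converges in $A$.

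Cyclicity of the trace gives $\tr(C_x\partial_a(C_n^k))=k\tr(C_xC_n^{k-1}\partial_aC_n)$. Summing the logarithmic series,
\[
\tr(C_x\,\partial_aC_\ell)=\tr\big(C_x(1+C_n)^{-1}\partial_aC_n\big).
\]
By \eqref{idem}, $\tr(C_xC_\gamma^{-1}\partial_aC_\gamma)=0$. So the right side equals $\tr(C_xC_s^{-1}\partial_aC_s)$, and \eqref{tr1} applies.
\end{proof}

Write $\ell=\sum\ell^b\phi_b$ with $\ell^b\in\OO$, and define a derivation of $\OO$ by
\[
v=\partial_\lambda+\sum_b\ell^b\partial_b .
\]

\begin{proposition}\label{stable}
Every discriminant ideal $D_j(A/\OO)$ is stable under $v$.
\end{proposition}

\begin{proof}
Let $\Omega$ be an algebraic closure of the fraction field of $\OO$. The derivations $\partial_\lambda$ and $\partial_a$ extend uniquely to $\Omega$. By linearity, \eqref{tr2} holds for all $x\in A\otimes\Omega$.

Let $\chi$ be a character of $A\otimes\Omega$. Let $e$ be the matrix of the corresponding primitive idempotent, and $m$ its rank. For $y\in A$ we have $\tr(eC_y)=m\chi(y)$. Hence \eqref{idem} gives $\tr(e\,\partial C_y)=m\,\partial\chi(y)$ for each of our derivations $\partial$. Put $p_a=\chi(\phi_a)$. Then \eqref{sym} and \eqref{tr2} yield
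\[
\partial_ap_b=\partial_bp_a,\qquad
\partial_\lambda p_a=-\partial_a\Big(\sum_b\ell^bp_b\Big).
\]
Combining them,
\[
v(p_a)=-\sum_b(\partial_a\ell^b)\,p_b .
\]
The matrix $J=[\partial_a\ell^b]$ has entries in $\OO$ and does not depend on $\chi$. By \eqref{gram},
\[
v(h)=-Jh-hJ^{\mathsf T}.
\]
By multilinearity of determinants in rows and columns, $v$ sends each $j\times j$ minor of $h$ to an $\OO$-linear combination of such minors.
\end{proof}

\subsection{Proof of the Main Theorem - II}
\begin{proof}[Proof of part {\rm(c)}]
We must show that a nonzero ideal $D_j(A/\OO)$ is not contained in $\lambda\OO$. Choose an element $\lambda^kd$ of it, with $\lambda\nmid d$ and $k$ minimal. If $k\geq1$, then
\[
v(\lambda^kd)=\lambda^{k-1}\big(kd+\lambda v(d)\big)
\]
has $\lambda$-order exactly $k-1$. It lies in the ideal by Proposition \ref{stable}, a contradiction. So $k=0$.
\end{proof}

\begin{proof}[Proof of parts {\rm(d)} and {\rm(e)}]
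A general one-parameter subgroup has the same fixed points as the torus, so we may assume that the torus is $T$. By (c), it is enough to show that the equivariant discriminant is nonzero. It is a series in $t$ and nonnegative powers of $q$. Its constant term is the discriminant of the equivariant Chen--Ruan ring. So it suffices to show that this ring is semisimple over $\overline{\C(\lambda)}$. This is standard, and we recall the argument.

By localization, the ring is a product over the fixed points $x$. Let $\Gamma_x$ be the stabilizer of $x$, and decompose the tangent space at $x$ into $T$-weight spaces $W_w$. They are $\Gamma_x$-modules, and every weight $w$ is nonzero because $x$ is isolated. Write $\age_w(g)$ for the age of $g$ on $W_w$. The factor belonging to $x$ consists of the $\Gamma_x$-invariants in the algebra with basis $\{1_g\}_{g\in\Gamma_x}$ and product
\[
1_g\cdot1_{g'}=\prod_w(w\lambda)^{\age_w(g)+\age_w(g')-\age_w(gg')}\;1_{gg'}.
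\]
Here the exponent is the rank of the weight $w$ part of the obstruction bundle, plus the codimension of $W_w^{\langle g,g'\rangle}$ in $W_w^{gg'}$.

Choose a $|\Gamma_x|$-th root of each $w\lambda$, and divide $1_g$ by $\prod_w(w\lambda)^{\age_w(g)}$. This identifies the algebra with the group algebra of $\Gamma_x$, compatibly with conjugation. The invariants form the center of the group algebra, which is semisimple. This proves (d).

For (e), apply (d) to $X$ with the action of a maximal torus of $G$, and then apply (b).
\end{proof}

\section{Quotients, symmetric powers and weighted flag varieties}\label{apps}

\subsection{Generic semisimplicity}
Let $G$ be a connected reductive group with maximal torus $T_G$.

\begin{corollary}
Let $X$ be a smooth projective $G$-variety with finitely many orbits, for instance a spherical variety. The following orbifolds have generically semisimple quantum cohomology:
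\begin{enumerate}
\item[(a)] $[X/\Gamma]$, for every finite subgroup $\Gamma$ of $G$;
\item[(b)] $[X^n/\Sigma]$, for every $n$ and every subgroup $\Sigma$ of the symmetric group $S_n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each $G$-orbit contains finitely many $T_G$-fixed points, so $X^{T_G}$ is finite. Thus (a) follows from part (e) of the Main Theorem.

The diagonal action of $T_G$ on $X^n$ commutes with $\Sigma$. Since $T_G$ is connected, its fixed points on $X^n/\Sigma$ are the images of those on $X^n$. So (b) follows from part (d).
\end{proof}

Let $\widehat Y$ be the affine cone over a flag variety $Y=G/P$ in an equivariant projective embedding. Choose a cocharacter of $T_G\times\C^\times$ which acts on the ambient vector space with positive weights. The quotient stack $[(\widehat Y\setminus0)/\C^\times]$ is a \emph{weighted flag variety} in the sense of Corti and Reid \cite{CoR}.

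\begin{corollary}
Every weighted flag variety has generically semisimple quantum cohomology.
\end{corollary}

\begin{proof}
The torus $T_G\times\C^\times$ acts on it. The fixed points are the one-dimensional orbits of this torus in $\widehat Y\setminus0$, and these correspond to the finitely many points of $Y^{T_G}$. Apply part (d).
\end{proof}

\subsection{Examples}
(1) The small quantum cohomology of a Grassmannian $\mathrm{Gr}(k,n)$ is semisimple \cite{A}. By part (b), the same holds for $[\mathrm{Gr}(k,n)/\Gamma]$, for every finite subgroup $\Gamma$ of $\mathrm{PGL}_n(\C)$.

(2) The small quantum cohomology of the isotropic Grassmannian $\mathrm{IG}(2,6)$ is not semisimple; see \cite{GMS}. By parts (b) and (e), for every finite subgroup $\Gamma$ of $\mathrm{Sp}_6(\C)$, the orbifold $[\mathrm{IG}(2,6)/\Gamma]$ has non-semisimple small quantum cohomology and generically semisimple big quantum cohomology. So the deformation parameters cannot be dropped from (d) and (e).

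\end{document}
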